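\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\B}{\mathscr B}
\newcommand{\I}{\mathscr I_{(2s)}}
\newcommand{\kk}{\mathsf k}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\title[A converse to intertwining]{A converse to intertwining: the Yamabe equation for Baouendi--Grushin operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of the Yamabe equation for the conformal fractional powers of the Baouendi--Grushin operator, in all dimensions, without assuming symmetry, decay or finite energy. We deduce the sharp Sobolev inequalities with all their extremals, and the classification of partially symmetric solutions in every group of Heisenberg type. We also solve the uniqueness problem of Monti and Morbidelli for Grushin operators of arbitrary exponent.
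\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper concerns the converse of an intertwining formula from conformal CR geometry. The model for what we have in mind is Euclidean. The operator $(-\Delta)^s$ sends $(1+|x|^2)^{-\frac{n-2s}2}$ to a multiple of $(1+|x|^2)^{-\frac{n+2s}2}$, and this produces a family of positive solutions of $(-\Delta)^su=u^{\frac{n+2s}{n-2s}}$ in $\R^n$. The converse is that there are no others. It is due to Caffarelli, Gidas and Spruck \cite{CGS} for $s=1$, and to Chen, Li and Ou \cite{CLO} and Y.\,Y. Li \cite{Li} in general.

Let now $\mathbb G\cong\R^m_z\times\R^k_\sigma$ be a group of Heisenberg type, with horizontal Laplacian $\mathscr L$ and conformal fractional powers $\mathscr L_s$. Put $Q=m+2k$ and
\begin{gather*}
p=\frac{Q+2s}{Q-2s},\qquad \alpha=\frac{Q-2s}4,\qquad \beta=\frac{Q+2s}4,\\
\alpha'=\frac{m+2-2s}4,\qquad \beta'=\frac{m+2+2s}4,\qquad C_s=\frac{\G(\beta)\G(\beta')}{\G(\alpha)\G(\alpha')}.
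\end{gather*}
The intertwining formula of Cowling--Haagerup \cite{CH} and Roncal--Thangavelu \cite{RT}, which Garofalo and Tralli \cite{GT} derived from the heat equation, says that the functions
\begin{equation}\label{uy}
u_y(z,\sigma)=C_s^{\alpha/s}\left(\frac{16y^2}{(|z|^2+y^2)^2+16|\sigma|^2}\right)^{\alpha},\qquad y>0,
\end{equation}
solve $\mathscr L_su=u^p$. They are radial in $z$, and on such functions $\mathscr L$ acts as the Baouendi--Grushin operator
\[
\B=\Delta_z+\frac{|z|^2}4\Delta_\sigma .
\]
The formula is therefore a statement about $\B$, an operator which makes sense for all $m,k\ge1$. With $|D|=(-\Delta_\sigma)^{1/2}$, its conformal powers are
\[
\B_s=2^s|D|^s\,\frac{\G(-\frac12\B|D|^{-1}+\frac{1+s}2)}{\G(-\frac12\B|D|^{-1}+\frac{1-s}2)} .
\]
The spectrum of $-\B|D|^{-1}$ is $\{\frac m2,\frac m2+1,\dots\}$. Hence $\B_s$ is positive for $0<s<\frac m2+1$, and it acquires a kernel at $s=\frac m2+1$. By Euler's beta integral its inverse is, as in \cite{GTfeel},
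\begin{equation}\label{riesz}
\I=\frac1{\G(s)}\int_0^\infty t^{s-1}P_{(s),t}\,dt,\qquad P_{(s),t}=\left(\frac{t|D|}{\sinh t|D|}\right)^{1-s}e^{t\B}.
\end{equation}
This operator has a positive kernel. We may thus write the Yamabe equation $\B_su=u^p$ in the form
\begin{equation}\label{yam}
u=\I(u^p)\qquad\text{in }\R^m\times\R^k,
\end{equation}
which requires no condition at infinity. Our main result is the following.

\begin{theorem}[Converse of intertwining]\label{T:main}
Let $m,k\ge1$ and $0<s<\frac m2+1$. The positive continuous solutions of \eqref{yam} are exactly the functions $u_y(z,\sigma-\sigma_0)$, with $y>0$ and $\sigma_0\in\R^k$.
\end{theorem}

Solutions in $L^{p+1}$ are continuous by Lemma \ref{L:pot}, so the theorem covers those of finite energy. It has two consequences.

\begin{corollary}\label{C:sharp}
For $m,k,s$ as above and every real $f\in L^{\frac{2Q}{Q+2s}}(\R^{m+k})$,
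\begin{equation}\label{hls}
\int f\,\I f\le \frac1{\mathcal S}\,\|f\|^2_{\frac{2Q}{Q+2s}},\qquad
\mathcal S=4^sC_s\left(2^m\pi^{\frac{m+k}2}\frac{\G(\frac{m+k}2)}{\G(m+k)}\right)^{\frac{2s}Q}.
\end{equation}
Equality holds exactly for the multiples of $u_y(z,\sigma-\sigma_0)^p$. By duality, $\mathcal S$ is the best constant in $\int u\,\B_su\ge\mathcal S\|u\|_{p+1}^2$, and the extremals are the multiples of $u_y(z,\sigma-\sigma_0)$.
\end{corollary}

\begin{corollary}\label{C:H}
Let $\mathbb G$ be any group of Heisenberg type and $0<s<\frac m2+1$. Let $u$ be a positive continuous solution of $u=\mathscr L_s^{-1}(u^p)$ with partial symmetry, that is, some left translate of $u$ depends on $z$ only through $|z|$. Then $u$ is a left translate of some $u_y$.
\end{corollary}

In the local case we can treat every exponent $\gamma>0$ in the operator
\[
\mathscr G=\Delta_z+(1+\gamma)^2|z|^{2\gamma}\Delta_\sigma .
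\]
For $\gamma=1$ this is $\B$ after a rescaling of $\sigma$. For other $\gamma$ no explicit solution is known in general.

\begin{theorem}[Uniqueness for every exponent]\label{T:gamma}
Let $m,k\ge1$, $\gamma>0$ and $Q=m+(1+\gamma)k$. Every positive solution $u\in C^2(\R^{m+k})$ of
\begin{equation}\label{mm}
-\mathscr Gu=u^{\frac{Q+2}{Q-2}}
\end{equation}
is radial in $z$. Any two such solutions differ by a translation in $\sigma$ and a dilation $u\mapsto\ell^{\frac{Q-2}2}u(\ell z,\ell^{1+\gamma}\sigma)$.
\end{theorem}

Let us place these results among the earlier ones. The uniqueness problem for \eqref{mm} comes from the work of Monti and Morbidelli \cite{MM}. They proved invariance under Kelvin transforms (Theorem A below), and obtained uniqueness for $m=k=1$, and for $m\ge3$, $k=1$ among functions radial in $z$. Dou, Sun, Wang and Zhu \cite{DSWZ} classified the solutions radial in $z$ for $(m,k)\ne(2,1)$. Sharp constants in low dimensions were found by Beckner \cite{Be}. To our knowledge, radial symmetry in $z$ had remained open for $m\ge 2$, and no classification was available for $\B_s$ with $s\neq1$.

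For $s=1$, finite energy and groups of Iwasawa type, Corollary \ref{C:H} is the theorem of Garofalo and Vassilev \cite{GV}; see \cite{MFS} for a related equation. They conjectured that, for $s=1$ and finite energy, the conclusion holds in every group of Heisenberg type without symmetry. This is known in the Iwasawa groups \cite{JL,IMV,Lin}, and in the Heisenberg group also without finite energy \cite{JLi}. Sharp inequalities for $\mathscr L_s$ are proved in \cite{FL,QY,WY,ZY}. We do not prove the Garofalo--Vassilev conjecture. Our theorems are free of symmetry assumptions for $\B$ and $\mathscr G$, but not for $\mathscr L$.

We now describe the ideas. Reflection in a plane $z_1=c$ is not a symmetry of $\mathscr G$. It produces an error proportional to $\Delta_\sigma u$, which has no sign, and so the usual method of moving planes breaks down. Following Pacella \cite{Pa}, we use the convexity of $u^p$ and track the first eigenvalue of the linearised equation in the half-space. The error then has to be tested against one function only, the first eigenfunction. The heat semigroup shows that this function is radially decreasing in $\sigma$, and against such functions the error has the right sign.

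For $\B_s$ there is more structure. Moving spheres give invariance under a copy of $O(k+1)$. On functions with this invariance $\I$ turns out to coincide with a \emph{rotation invariant} operator on the round sphere $\mathbb S^{m+k}$. The two operators differ on first harmonics of $O(k+1)$, where the round one is strictly smaller. A hemisphere which is critical for \eqref{yam} is therefore strictly stable for the round equation, and this forces the solution to be constant on the sphere.

Section \ref{S:gamma} contains the general tools, a symmetry theorem for the non-conformal powers $(-\mathscr G)^s$, and the proof of Theorem \ref{T:gamma}. In Section \ref{S:conf} we establish two lemmas on the kernel of $\I$, and then prove Theorem \ref{T:main} and its corollaries.

\section{Non-conformal powers and arbitrary exponents}\label{S:gamma}

We write $x=(z,\sigma)$ and identify integral operators with their kernels. In this section $Q=m+(1+\gamma)k$, $0<2s<Q$ and $p=\frac{Q+2s}{Q-2s}$.

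Call a kernel $S\ge0$ \emph{tame} if for every $\varepsilon>0$ one can write $S=S'+S''$, where $S',S''\ge0$, $S'$ is Hilbert--Schmidt and $\|S''\|_{L^2\to L^2}<\varepsilon$. If $0\le S_n\le S$, then $S_n$ differs from $\min(S_n,S')$ by at most $S''$. Dominated convergence thus gives the following fact, which is the source of all continuity statements about eigenvalues below:
\begin{equation}\label{tame}
\parbox{.82\textwidth}{\emph{nonnegative kernels dominated by a fixed tame kernel are compact, and among them a.e.\ convergence implies norm convergence.}}
\end{equation}

The first lemma is standard, see \cite{Va} for (i).

\begin{lemma}\label{L:pot}
Let $P_t$, $t>0$, be continuous symmetric kernels with $0\le P_t\le Ct^{-Q/2}$ and $P_t1=1$. Set $K=\frac1{\G(s)}\int_0^\infty t^{s-1}P_t\,dt$.
\begin{itemize}
\item[(i)] $K:L^r\to L^q$ is bounded if $1<r<\frac Q{2s}$ and $\frac1q=\frac1r-\frac{2s}Q$. If $f\in L^{r_1}\cap L^{r_2}$ with $1\le r_1<\frac Q{2s}<r_2<\infty$, then $Kf$ is bounded and continuous.
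\item[(ii)] If $0\le V\in L^{Q/2s}$, then $V^{1/2}KV^{1/2}$ is tame.
\item[(iii)] Every solution $0\le u\in L^{p+1}$ of $u=K(u^p)$ is bounded and continuous.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|P_t\|_{r\to r}\le1$ and $\|P_t\|_{r\to\infty}\le Ct^{-Q/2r}$. The part $t<T$ of $K$ has norm $O(T^s)$ on $L^r$, and the part $t>T$ has norm $O(T^{s-Q/2r})$ from $L^r$ to $L^\infty$. This gives the weak type $(r,q)$, and Marcinkiewicz interpolation gives the strong type. For $f\in L^{r_1}\cap L^{r_2}$ the integral in $t$ converges uniformly. This proves (i).

By (i), $\|gKg'\|_{2\to2}\le C\|g\|_{Q/s}\|g'\|_{Q/s}$. In (ii) we may therefore assume that $V$ is bounded with bounded support. Then the part $t<T$ has norm $O(T^s)$, and the rest is Hilbert--Schmidt.

For (iii), fix $q\in(p+1,\infty)$. If $N$ is large, $g\mapsto K(u^{p-1}1_{\{u>N\}}g)$ is a strict contraction on both $L^{p+1}$ and $L^q$. Moreover $K(u^p1_{\{u\le N\}})$ lies in both spaces. The Neumann series gives $u\in L^q$, and (i) applies.
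\end{proof}

The next lemma replaces the maximum principle. Let $D$ be a $\sigma$-finite measure space and $L$ a symmetric, a.e.\ positive kernel on $D$. Let $0<u\in L^{p+1}(D)$ and $V=pu^{p-1}$, and suppose that $S=V^{1/2}LV^{1/2}$ is compact. By the Perron--Frobenius theorem, $\mu=\|S\|$ is a simple eigenvalue with an eigenfunction $\phi>0$. We call $\mu$ the \emph{eigenvalue of $L$ at $u$}, and we put $\psi=V^{1/2}\phi$. For $0\le\phi_0\not\equiv0$, the functions $2^{-n}(1+S/\mu)^n\phi_0$ converge to a positive multiple of $\phi$. Hence
\begin{equation}\label{cone}
\parbox{.82\textwidth}{\emph{$\phi$ belongs to every nonzero closed convex cone of nonnegative functions which is preserved by $S$.}}
\end{equation}

\begin{lemma}\label{L:convex}
In this situation, let $v>0$ satisfy
\begin{equation}\label{diff}
u-v=L(u^p)-L(v^p)-E\qquad\text{in }D,
\end{equation}
all terms being finite a.e.
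\begin{itemize}
\item[(a)] If $\mu<1$ and $E=0$, then $u\le v$.
\item[(b)] If $\mu=1$ and $\psi v,\psi E\in L^1(D)$, then $\int_D\psi E\le0$, with equality only if $u=v$.
\end{itemize}
\end{lemma}

\begin{proof}
By convexity $u^p-v^p\le V(u-v)$, strictly where $u\ne v$. In case (a), the function $g=V^{1/2}(u-v)^+\in L^2$ satisfies $0\le g\le Sg$, so $g=0$.

In case (b) we have $L\psi=\psi/V$. Thus $\psi u$ and $\psi L(u^p)$ are integrable, and by \eqref{diff} so is $\psi L(v^p)$. Integrating \eqref{diff} against $\psi$ we find
\[
\int_D\psi E=\int_D\frac\psi V\big(u^p-v^p-V(u-v)\big),
\]
and the claim follows.
\end{proof}

We apply these lemmas to the heat semigroup $P_t=e^{t\mathscr G}$. Let $Z$ be the Brownian motion in $\R^m$ with generator $\Delta$. The Feynman--Kac formula gives
\begin{equation}\label{fk}
P_tf(z,\cdot)=\mathbb E_z\big[e^{A_t\Delta_\sigma}f(Z_t,\cdot)\big],\qquad A_t=(1+\gamma)^2\int_0^t|Z_\tau|^{2\gamma}d\tau .
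\end{equation}
The Fourier transform of the kernel in $\sigma-\sigma'$ is $e^{-tH_\la}(z,z')$, where $H_\la=-\Delta+(1+\gamma)^2|\la|^2|z|^{2\gamma}$. The lowest eigenvalue of $H_\la$ is a constant times $|\la|^{2/(1+\gamma)}$. Factoring through $L^2$ we obtain $e^{-tH_\la}(z,z')\le Ct^{-m/2}\exp(-ct|\la|^{2/(1+\gamma)})$. Integration in $\la$ shows that $P_t$ is continuous and at most $Ct^{-Q/2}$. So Lemma \ref{L:pot} applies to $K=(-\mathscr G)^{-s}$.

\begin{theorem}[Non-conformal symmetry]\label{T:sym}
Let $0<2s<Q$, and let $0<u\in L^{p+1}(\R^{m+k})$ solve $u=(-\mathscr G)^{-s}(u^p)$. Then, after a translation in $\sigma$, $u$ depends only on $|z|$ and $|\sigma|$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:pot}, $u$ is continuous and $V^{1/2}KV^{1/2}$ is tame. All the kernels $L$ below satisfy $0\le L\le K$, so \eqref{tame} applies. By H\"older's inequality the corresponding $\psi$ lies in $L^{(p+1)/p}$, the dual of $L^{p+1}$.

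\emph{Step 1: the variable $\sigma$.} Fix a unit vector $e\in\R^k$. Let $D_c=\{\sigma\cdot e>c\}$, let $x^c$ be the reflection of $x$ in $\partial D_c$, and put $v(x)=u(x^c)$. Then \eqref{diff} holds with $E=0$ and $L(x,x')=K(x,x')-K(x^c,x')$. This kernel is positive on $D_c\times D_c$, because by \eqref{fk} $K$ is a superposition of Gaussians in $\sigma-\sigma'$. Its eigenvalue $\mu(c)$ is continuous and tends to $0$ as $c\to+\infty$.

If $\mu(c)<1$ for all $c$, Lemma \ref{L:convex}(a) makes $u$ nonincreasing in the direction $e$, which contradicts $u\in L^{p+1}$. So there is a largest $c=c(e)$ with $\mu(c)=1$. By Lemma \ref{L:convex}, $u$ is symmetric about $\partial D_{c(e)}$ and nonincreasing beyond it. Translate so that $c(e)=0$ for the coordinate vectors. Then $u$ is even in $\sigma$. Since $\partial D_{c(e)}$ bisects $\int u^{p+1}$, we get $c(e)=0$ for every $e$. Thus $u(z,\cdot)$ is \emph{symmetric decreasing}, by which we mean nonnegative, radial and nonincreasing.

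\emph{Step 2: the variable $z$.} For $c\ge0$ let now $D_c=\{z_1>c\}$, $z^c=(2c-z_1,z_2,\dots,z_m)$ and $v(z,\sigma)=u(z^c,\sigma)$. Start $Z$ at a point $z$ with $z_1>c$, and let $T$ be the first time it hits $\{z_1=c\}$. Define
\[
Lg(z,\cdot)=\frac1{\G(s)}\int_0^\infty t^{s-1}\,\mathbb E_z\big[1_{\{t<T\}}\,e^{A_t\Delta_\sigma}g(Z_t,\cdot)\big]dt .
\]
The kernel of $L$ is an expectation over the Brownian bridges from $z$ to $z'$ which stay in $\{z_1>c\}$. It is positive on $D_c\times D_c$, and symmetric by time reversal. It depends a.e.\ continuously on $c$, since the minimum of a bridge has no atoms. Hence the eigenvalue $\mu(c)$ of $L$ at $u$ is continuous on $[0,\infty)$ and tends to $0$ at infinity.

Multiplication by $V^{1/2}$ and the operators $e^{\tau\Delta_\sigma}$ preserve the cone of functions which are symmetric decreasing in $\sigma$. By \eqref{cone}, $\psi(z,\cdot)$ is symmetric decreasing for a.e.\ $z$.

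We use the mirror coupling \cite{LR}. Let $Z^*_t$ be the reflection of $Z_t$ for $t\le T$, and $Z_t^*=Z_t$ afterwards. This is a Brownian motion started at $z^c$. Let $A_t^*$ be its functional in \eqref{fk}. Writing $u(z,\cdot)$ by means of $Z$ and $u(z^c,\cdot)$ by means of $Z^*$, we obtain \eqref{diff} with
\begin{equation}\label{E}
E(z,\cdot)=\frac1{\G(s)}\int_0^\infty t^{s-1}\,\mathbb E_z\Big[\big(e^{A_t^*\Delta_\sigma}-e^{A_t\Delta_\sigma}\big)u^p(Z_t^*,\cdot)\Big]dt .
\end{equation}
The first of the two terms in \eqref{E} equals $v$, and the second is at most $u+L(v^p)$. Both lie in $L^{p+1}$, so we may integrate against $\psi$ and use Fubini's theorem.

If $f,g\not\equiv0$ are symmetric decreasing on $\R^k$ and vanish at infinity, then $\tau\mapsto\int g\,e^{\tau\Delta}f$ is strictly decreasing where it is finite. Indeed, by the layer cake formula it suffices to treat indicator functions of balls. In that case the integral is the Gaussian average of $(f*g)(\sqrt\tau\,\cdot)$, and $f*g$ is symmetric decreasing and not constant.

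Let $c>0$. Then $|Z^*_t|<|Z_t|$ for $t<T$, so $A_t^*<A_t$ for all $t>0$. It follows that $\int\psi E>0$, and Lemma \ref{L:convex}(b) shows that $\mu(c)\ne1$. By continuity, $\mu(c)<1$ for all $c>0$ and $\mu(0)\le1$.

For $c=0$ we have $A_t^*=A_t$ and $E=0$. Lemma \ref{L:convex} then gives $u(z,\sigma)\le u(z^0,\sigma)$ for $z_1>0$. The same argument applies to every half-space of $\R^m$ whose boundary contains the origin, in particular to the opposite one. So $u$ is invariant under all reflections in $O(m)$.
\end{proof}

To pass from symmetry to uniqueness we need Kelvin transforms. Let $\rho=|z|^{1+\gamma}$, and regard $X=(\rho,\sigma)$ as a point of the closed upper half-space model of the hyperbolic space $H^{k+1}$. Given $\nu>0$, $\sigma_0\in\R^k$ and $r>0$, set
\begin{equation}\label{kelvin}
\begin{gathered}
j(x)=\frac{r^2}{\rho^2+|\sigma-\sigma_0|^2},\qquad \Phi(x)=\big(j^{\frac1{1+\gamma}}z,\ \sigma_0+j(\sigma-\sigma_0)\big),\\
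u_{\sigma_0,r}=j^\nu\,u\circ\Phi .
\end{gathered}
\end{equation}
We shall use the following known results.

\begin{thmA}[Monti--Morbidelli \cite{MM}]
Let $u\in C^2(\R^{m+k})$ be a positive solution of \eqref{mm}, and let $\nu=\frac{Q-2}{2(1+\gamma)}$. For every $\sigma_0\in\R^k$ there is $r>0$ such that $u=u_{\sigma_0,r}$.
\end{thmA}

\begin{thmB}[Y.\,Y. Li \cite{Li}]
\emph{(i)} Let $f$ be positive and continuous on $\R^k$, and let $\nu>0$. Suppose that for every $\sigma_0$ there is $r>0$ such that $f(\sigma)=j^\nu f(\sigma_0+j(\sigma-\sigma_0))$ for all $\sigma\ne\sigma_0$, where $j=r^2|\sigma-\sigma_0|^{-2}$. Then $f=c\,(d^2+|\sigma-\bar\sigma|^2)^{-\nu}$ for some $c,d>0$ and $\bar\sigma\in\R^k$.

\emph{(ii)} If $0<2s<m$ and $1<q<\frac{m+2s}{m-2s}$, the equation $u=(-\Delta)^{-s}(u^q)$ has no positive continuous solution in $\R^m$.
\end{thmB}

The hyperbolic reading of Kelvin invariance in the next lemma is that of \cite{MM}.

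\begin{lemma}\label{L:hyp}
Let $u$ be positive and continuous, and suppose that for every $\sigma_0$ there is $r>0$ with $u=u_{\sigma_0,r}$. After a translation in $\sigma$ and a dilation, this radius is necessarily $r=(1+|\sigma_0|^2)^{1/2}$, and $\rho^\nu u$ depends only on $z/|z|$ and on the hyperbolic distance from $X$ to $(1,0)$.
\end{lemma}

\begin{proof}
By Theorem B(i) we may assume $u(0,\sigma)=c(1+|\sigma|^2)^{-\nu}$. Letting $|\sigma|\to\infty$ in $u(0,\sigma)=u_{\sigma_0,r}(0,\sigma)$ gives $r^2=1+|\sigma_0|^2$. So the hemisphere $\{j=1\}$ passes through $(1,0)$. The identity $u=u_{\sigma_0,r}$ says that, for fixed $z/|z|$, the function $\rho^\nu u$ is invariant under the hyperbolic reflection in this hemisphere. These reflections are dense among those fixing $(1,0)$, and the latter generate the isotropy group $O(k+1)$.
\end{proof}

What remains is an ordinary differential equation. We treat it with the energy of Kwong and Li \cite{KL}, used in hyperbolic space by Mancini and Sandeep \cite{MS}, and with the comparison argument of Shioji and Watanabe \cite{SW}.

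\begin{proof}[Proof of Theorem \ref{T:gamma}]
Take $s=1$ and $\nu=\frac{Q-2}{2(1+\gamma)}$. Theorem A gives $u\le C(1+|X|)^{-2\nu}$, so $u\in L^{p+1}\cap L^\infty$. By It\^o's formula $u=P_tu+\int_0^tP_\tau(u^p)d\tau$, and letting $t\to\infty$ we get $u=K(u^p)$. By Theorem \ref{T:sym}, $u$ is radial in $z$.

Normalise $u$ as in Lemma \ref{L:hyp}. Then $w=(1+\gamma)^{-\frac2{p-1}}\rho^\nu u$ is a function of the hyperbolic distance $r$ from $(1,0)$ alone. On functions radial in $z$,
\[
\mathscr G=(1+\gamma)^2|z|^{2\gamma}\Big(\partial_\rho^2+\frac{2\nu-k+1}\rho\,\partial_\rho+\Delta_\sigma\Big).
\]
Therefore \eqref{mm} becomes
\begin{equation}\label{ode}
w''+k\coth r\,w'+\nu(k-\nu)w+w^p=0,\qquad w'(0)=0 .
\end{equation}
On the segment $\sigma=0$, $\rho<1$ we have $\rho=e^{-r}$. Hence, as $r\to\infty$, $e^{\nu r}w$ has a positive limit and $w'/w\to-\nu$.

\emph{A positive energy.} Write $\mathsf S=\sinh r$, and set
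\[
a=\frac{2k}{p+3}=\frac{k(Q-2)}{2(Q-1)},\qquad b=a(p-1)=2k-4a=\frac{2k}{Q-1}.
\]
Since $Q-1\ge(1+\gamma)k$, we have $a\le\nu$, $a<\frac k2$ and $0<b<2$. The function $v=\mathsf S^aw$ is bounded and satisfies $\mathsf S^bv''+\frac12(\mathsf S^b)'v'+Gv+v^p=0$, where
\[
G=A\,\mathsf S^b+B\,\mathsf S^{b-2},\qquad A=(\nu-a)(k-a-\nu),\qquad B=a(a+1-k).
\]
Consequently $\mathcal E=\frac12\mathsf S^bv'^2+\frac12Gv^2+\frac1{p+1}v^{p+1}$ satisfies
\[
\mathcal E'=\tfrac12G'v^2,\qquad G'=\mathsf S^{b-3}\cosh r\,\big(Ab\,\mathsf S^2-B(2-b)\big).
\]
We claim that $\mathcal E>0$ on $(0,\infty)$. If $A<0$, then $\mathcal E=O(e^{2(k-a-\nu)r})\to0$ at infinity. If $A\ge0$, then $\mathcal E\ge\frac12B\,\mathsf S^{b-2}v^2\to0$. In both cases $\liminf_{r\to\infty}\mathcal E\ge0$.

For $k=1$ we have $B>0$. So either $A\ge0$ and $G>0$, or $A<0$ and $\mathcal E'<0$, and the claim follows. For $k\ge2$ we have $B<0$, and $\mathcal E=O(r^{2(k-a-1)})\to0$ as $r\to0$. Moreover $\mathcal E'$ is positive near $0$ and changes sign at most once. The claim follows again.

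\emph{Comparison.} Let $u_1\ne u_2$ be normalised solutions, with associated $w_i,v_i,\mathcal E_i$, and let $q=w_2/w_1$. By uniqueness for the initial value problem \eqref{ode} we may assume $q(0)>1$. We have
\begin{equation}\label{wr}
(\mathsf S^kw_1^2q')'=\mathsf S^kw_1^{p+1}(q-q^p).
\end{equation}
The function
\begin{equation}\label{Y}
Y=q^2\mathcal E_1-\mathcal E_2=-\frac12\mathsf S^bv_1^2\,qq'\Big(\frac{v_1'}{v_1}+\frac{v_2'}{v_2}\Big)+\frac{v_1^{p+1}}{p+1}(q^2-q^{p+1})
\end{equation}
satisfies $Y(0+)=0$ and $Y'=2qq'\mathcal E_1$. By \eqref{wr}, $q'<0$ as long as $q\ge1$. At a first positive zero $r_0$ of $q'$ we would thus have $q(r_0)<1$ and $Y(r_0)>0$, although $Y'<0$ on $(0,r_0)$. Hence $q'<0$ everywhere, and $Y$ is negative and decreasing.

The symmetry of $K$ gives $\int u_1^pu_2=\int u_1u_2^p$. This says that the right-hand side of \eqref{wr} has integral zero on $(0,\infty)$. It follows that $q<1$ for large $r$, and that $q'=O(e^{-(p-1)\nu r})$. The last term of \eqref{Y} is then positive for large $r$, and the first is
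\[
O\Big(e^{(p+1)(a-\nu)r}\Big|\frac{v_1'}{v_1}+\frac{v_2'}{v_2}\Big|\Big).
\]
Since $v_i'/v_i\to a-\nu$, this tends to $0$ both when $a<\nu$ and when $a=\nu$. So $\liminf_{r\to\infty}Y\ge0$, a contradiction.
\end{proof}

\section{Conformal powers}\label{S:conf}

In this section we prove Theorem \ref{T:main}. We return to the notation of the introduction, and assume $0<s<\frac m2+1$. Then
\[
\alpha'>0,\qquad \alpha-\alpha'=\tfrac{k-1}2,\qquad \alpha+\beta=\tfrac Q2,\qquad \beta=p\alpha .
\]
From now on $\rho=|z|^2/4$ and $X=(\rho,\sigma)$. We use \eqref{kelvin} with this $\rho$, with $\gamma=1$ and with $\nu=\alpha$. Lemma \ref{L:hyp} is unaffected by the factor $\frac14$.

Hyperbolic symmetry no longer leads to an ordinary differential equation, so we need precise information on the kernel. For $R>0$ and $|\tau|<2R$ define
\begin{align}\label{k}
\kk(R,\tau)&=4\int_0^\infty\!\!\int_0^\infty a^{2\alpha-1}b^{2\alpha'-1}e^{-a^2R^2-b^2+ab\tau}\,da\,db\\
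&=\sum_{n=0}^\infty\frac{\tau^n}{n!}\,\G\big(\alpha+\tfrac n2\big)\G\big(\alpha'+\tfrac n2\big)R^{-2\alpha-n}.\notag
\end{align}
This function is positive, homogeneous of degree $-2\alpha$, strictly decreasing in $R$ and strictly increasing in $\tau$.

\begin{lemma}\label{L:kernel}
The family $P_{(s),t}$ satisfies the hypotheses of Lemma \ref{L:pot}. For $z\ne\pm z'$ the kernel of $\I$ is
\begin{equation}\label{K}
K(x,x')=c_0\,\kk(R,z\cdot z'),\qquad R^2=(\rho+\rho')^2+|\sigma-\sigma'|^2,
\end{equation}
where $c_0=2^{2\alpha-1}\pi^{\frac{k-1}2}\big/\big(\G(s)(4\pi)^{\frac m2}(2\pi)^k\big)$.
\end{lemma}

\begin{proof}
By Mehler's formula, the Fourier transform of $P_{(s),t}$ in $\sigma-\sigma'$ is
\begin{equation}\label{mehler}
\frac1{(4\pi t)^{\frac m2}}\Big(\frac{t|\la|}{\sinh t|\la|}\Big)^{2\alpha'}
e^{-\frac{|\la|}8\left(|z+z'|^2\tanh\frac{t|\la|}2+|z-z'|^2\coth\frac{t|\la|}2\right)} .
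\end{equation}
The product and partial fraction expansions show that $\log\frac{\sinh\xi}\xi$, $\xi\tanh\xi$ and $\xi\coth\xi$ are Bernstein functions of $\xi^2$. So \eqref{mehler} is completely monotone in $|\la|^2$. It is thus a superposition of Gaussians, and $P_{(s),t}\ge0$. Setting $\la=0$ gives $P_{(s),t}1=1$. Integrating in $\la$ gives continuity and the bound $Ct^{-Q/2}$.

In \eqref{riesz} we now substitute $\xi=|\la|\coth t|\la|$. Since $\xi^2-|\la|^2=(|\la|/\sinh t|\la|)^2=-d\xi/dt$, we find that $\G(s)(4\pi)^{\frac m2}(2\pi)^kK(x,x')$ equals
\[
\int_{\xi>|\la|}(\xi^2-|\la|^2)^{\alpha'-1}\,e^{\frac12z\cdot z'\sqrt{\xi^2-|\la|^2}}\,e^{-\xi(\rho+\rho')+i\la\cdot(\sigma-\sigma')}\,d\xi\,d\la .
\]
For $z\ne\pm z'$ we have $\frac12|z\cdot z'|<\rho+\rho'$, so the first exponential can be expanded and integrated term by term. By the formula of M. Riesz for the light cone \cite{Ri}, for $\delta>0$,
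\begin{multline*}
\int_{\xi>|\la|}(\xi^2-|\la|^2)^{\delta-1}e^{-\xi(\rho+\rho')+i\la\cdot(\sigma-\sigma')}d\xi\,d\la\\
=2^{2\delta+k-2}\pi^{\frac{k-1}2}\G(\delta)\G\big(\delta+\tfrac{k-1}2\big)R^{-2\delta-k+1}.
\end{multline*}
Taking $\delta=\alpha'+\frac n2$ and summing, we obtain \eqref{K}.
\end{proof}

The second lemma is what brings in the round sphere. Fix a unit vector $e\in\R^{k+1}$. Let $\vartheta$ be the coordinate along $e$ on $\mathbb S^k$, and let $\langle\cdot\rangle$ denote the average over $\mathbb S^k$.

\begin{lemma}\label{L:avg}
Let $0<\varrho<1$ and $|\tau|<2(1-\varrho)$, and put $R_\varrho=(1-2\varrho\vartheta+\varrho^2)^{1/2}$. Then
\begin{align}
\langle\kk(R_\varrho,\tau)\rangle&=\langle\kk(1,\tau+2\varrho\vartheta)\rangle,\label{avg0}\\
\langle\vartheta\,\kk(R_\varrho,\tau)\rangle&>\langle\vartheta\,\kk(1,\tau+2\varrho\vartheta)\rangle>0.\label{avg1}
\end{align}
\end{lemma}

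\begin{proof}
Let $c=\frac{k+1}2$ and $(c)_i=\G(c+i)/\G(c)$. For $F$ analytic near $0\in\R^{k+1}$ and small $\varrho$, Pizzetti's formulas read
\[
\langle F(\varrho\,\cdot)\rangle=\sum_{i\ge0}\frac{\varrho^{2i}\Delta^iF(0)}{4^i\,i!\,(c)_i},\qquad
\langle\vartheta F(\varrho\,\cdot)\rangle=\sum_{i\ge0}\frac{\varrho^{2i+1}\partial_e\Delta^iF(0)}{2\cdot4^i\,i!\,(c)_{i+1}}.
\]
With $A'=A-\frac{k-1}2$ we have $\Delta|\xi-e|^{-2A}=4AA'|\xi-e|^{-2A-2}$. Hence, for small $\varrho$ and then by analyticity for all $\varrho<1$,
\[
\langle R_\varrho^{-2A}\rangle=\sum_{i\ge0}\frac{(A)_i(A')_i}{i!\,(c)_i}\varrho^{2i},\qquad
\langle\vartheta R_\varrho^{-2A}\rangle=\sum_{i\ge0}\frac{(A)_{i+1}(A')_i}{i!\,(c)_{i+1}}\varrho^{2i+1}.
\]
In the same way, for $t>0$,
\[
\langle e^{2t\vartheta}\rangle=\sum_{i\ge0}\frac{t^{2i}}{i!\,(c)_i},\qquad
\langle\vartheta e^{2t\vartheta}\rangle=\sum_{i\ge0}\frac{t^{2i+1}}{i!\,(c)_{i+1}}>0 .
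\]
We use the series in \eqref{k} on the left of \eqref{avg0}, with $A=\alpha+\frac n2$, and the integral in \eqref{k} on the right. Both sides equal
\[
\sum_{n,i\ge0}\frac{\tau^n\varrho^{2i}}{n!\,i!\,(c)_i}\,\G\big(\alpha+\tfrac n2+i\big)\G\big(\alpha'+\tfrac n2+i\big).
\]
The sums converge absolutely, because $|\tau|<2(1-\varrho)\le2R_\varrho$. This proves \eqref{avg0}.

Next, put
\begin{gather*}
\Psi(a,b)=4(ab)^{\alpha+\alpha'-1}e^{-a^2-b^2+ab\tau}\langle\vartheta e^{2ab\varrho\vartheta}\rangle,\\
J(\delta)=\int_0^\infty\!\!\int_0^\infty\Big(\frac ab\Big)^\delta\Psi(a,b)\,da\,db .
\end{gather*}
By \eqref{k}, the middle term of \eqref{avg1} is $J(\frac{k-1}2)$. The left-hand term is
\[
\sum_{n,i\ge0}\frac{\tau^n\varrho^{2i+1}}{n!\,i!\,(c)_{i+1}}\,\G\big(\alpha+\tfrac n2+i+1\big)\G\big(\alpha'+\tfrac n2+i\big)=J\big(\tfrac{k+1}2\big).
\]
The function $\Psi$ is positive and symmetric in $a,b$. So $J(\delta)=\iint\cosh(\delta\log\frac ab)\Psi$ is strictly increasing for $\delta\ge0$, which proves \eqref{avg1}.
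\end{proof}

We now transfer the kernel to the sphere $\mathbb S^{m+k}\subset\R^m\times\R^{k+1}$. Let
\[
h=(1+\rho)^2+|\sigma|^2,\qquad \omega=(\zeta,\eta),\qquad \zeta=\frac z{\sqrt h},\qquad \eta=\frac{(1-|X|^2,\,2\sigma)}h ,
\]
and let $\eta_0$ be the first component of $\eta$. The map $X\mapsto\eta$ is the M\"obius map of the half-space onto the unit ball which sends $(1,0)$ to $0$. Its conformal factor is $2/h$, and $1-|\eta|^2=4\rho/h=|\zeta|^2$. Thus $\omega\in\mathbb S^{m+k}$, and
\[
\frac{4R^2}{hh'}=|\eta-\eta'|^2+|\zeta|^2|\zeta'|^2=1-2\eta\cdot\eta'+|\eta|^2|\eta'|^2=:[\eta,\eta']^2 .
\]
With $\theta=z/|z|$, the round measure is $d\omega=(1-|\eta|^2)^{\frac m2-1}d\eta\,d\theta$, a constant multiple of $h^{-Q/2}dx$. By \eqref{K} and homogeneity there is a constant $c_1>0$ such that
\begin{equation}\label{transfer}
h^\alpha\,\I(h^{-\beta}g)=\int_{\mathbb S^{m+k}}\mathcal K(\omega,\omega')g(\omega')d\omega',\qquad \mathcal K=c_1\kk\big([\eta,\eta'],2\zeta\cdot\zeta'\big).
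\end{equation}
We compare $\mathcal K$ with the rotation invariant kernel
\[
\kappa(\omega,\omega')=c_1\kk(1,2\,\omega\cdot\omega').
\]
The coefficients of the series \eqref{k} for $\kk(1,2t)$ are $O(n^{\alpha+\alpha'-3/2})$. So $\kappa\le C|\omega-\omega'|^{2s-m-k}$ if $2s<m+k$, and otherwise $\kappa$ has at most a logarithmic singularity. Since $m+k<Q$,
\begin{equation}\label{young}
\kappa(\omega,\cdot)\in L^{\frac Q{Q-2s}}(\mathbb S^{m+k}).
\end{equation}
In particular $\kappa$ is tame, as one sees by truncating it.

Let $O(k+1)$ act on $\eta$. We apply Lemma \ref{L:avg} with $\varrho=|\eta||\eta'|$ and $\tau=2\zeta\cdot\zeta'$. The condition $|\tau|<2(1-\varrho)$ holds whenever $|\eta|\ne|\eta'|$. From \eqref{avg0} we get
\begin{equation}\label{same}
\mathcal Kg=\kappa g\qquad\text{for every $O(k+1)$-invariant $g\ge0$.}
\end{equation}
From \eqref{avg1} and the Funk--Hecke formula on $\mathbb S^k$, $\kappa$ preserves the cone $\mathcal C$ of functions in $L^2(\mathbb S^{m+k})$ of the form $\eta_0\,\chi(\zeta)$ with $\chi\ge0$, and
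\begin{equation}\label{less}
\int g\,\kappa g<\int g\,\mathcal Kg\qquad\text{for }0\ne g\in\mathcal C .
\end{equation}
The last integral converges absolutely by Lemma \ref{L:pot}(i).

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{Step 1: the functions $u_y$ are solutions.} By \eqref{same}, $\mathcal K1=\kappa1$ is a constant $\Lambda$. That is, $\I(h^{-\beta})=\Lambda h^{-\alpha}$. Evaluating at $x=0$ and using the inversion in $\{|X|=1\}$, we get
\[
\Lambda=c_0\G(\alpha)\G(\alpha')\int|X|^{-2\alpha}h^{-\beta}dx=c_0\G(\alpha)\G(\alpha')\int h^{-\beta}dx .
\]
Integrating first in $\sigma$ and then in $z$ gives, for $\delta>Q/4$,
\begin{equation}\label{int}
\int h^{-\delta}dx=2^m\pi^{\frac{m+k}2}\frac{\G(\delta-\frac k2)\G(2\delta-\frac Q2)}{\G(\delta)\G(2\delta-k)} .
\end{equation}
The duplication formula now yields $\Lambda=(4^sC_s)^{-1}$. So exactly one positive multiple of $h^{-\alpha}$ solves \eqref{yam}, namely $u_y$ with $y=2$. Its dilates and $\sigma$-translates are the functions in the statement.

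\emph{Step 2: moving spheres.} We follow the scheme of \cite{Li}, using Lemma \ref{L:convex} for the comparisons. Let $u$ be a positive continuous solution. Fix $\sigma_0$ and $r$, and let $D=\{j>1\}$ and $v=u_{\sigma_0,r}$. By homogeneity,
\[
\widetilde K(x,x'):=j(x')^\alpha K(x,\Phi x')=c_0\kk(\widetilde R,z\cdot z'),
\]
where
\[
\widetilde R^2=R^2+r^2\big(1-j(x)^{-1}\big)\big(1-j(x')^{-1}\big).
\]
So $L=K-\widetilde K$ is symmetric, and $0<L\le K$ a.e.\ on $D\times D$. The Jacobian of $\Phi$ is $j^{\alpha+\beta}$. Changing variables outside $D$, we find
\[
u=K(1_Du^p)+\widetilde K(1_Dv^p),\qquad v=\widetilde K(1_Du^p)+K(1_Dv^p)\qquad\text{in }D.
\]
Thus \eqref{diff} holds with $E=0$. Since $u$ is locally bounded, Lemma \ref{L:pot}(ii) and \eqref{tame} apply. The eigenvalue $\mu(\sigma_0,r)$ of $L$ at $u$ is therefore continuous in $r$ and tends to $0$ as $r\to0$.

We also have $\psi v\in L^1(D)$. Indeed, $\psi\le CK\psi$ on the bounded set $D$, so $\psi$ is bounded by repeated use of Lemma \ref{L:pot}(i). Moreover, by \eqref{K},
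\[
\int_Dv^p=\int_{D^c}j^\alpha u^p\le Cr^{2\alpha}u(0,\sigma_0)<\infty .
\]
By Lemma \ref{L:convex}, for each $\sigma_0$ one of the following holds.
\begin{itemize}
\item[(I)] There is $r$ with $\mu(\sigma_0,r)=1$. Then $u=u_{\sigma_0,r}$, and so $|\sigma|^{2\alpha}u(0,\sigma)$ is bounded.
\item[(II)] For all $r$ we have $\mu(\sigma_0,r)<1$ and $u\le u_{\sigma_0,r}$ in $D$. Approaching $(0,\sigma_0)$, we get $\liminf_{|\sigma|\to\infty}|\sigma|^{2\alpha}u(0,\sigma)\ge r^{2\alpha}u(0,\sigma_0)$ for all $r$. So $|\sigma|^{2\alpha}u(0,\sigma)$ is unbounded.
\end{itemize}
Hence the same alternative holds for every $\sigma_0$.

Suppose it is (II). Take $\sigma_0=(c+r)e$, with $c\in\R$ and $e\in\R^k$ a unit vector, and let $r\to\infty$. We find that in every half-space $\{\sigma\cdot e>c\}$ the function $u$ is at most its reflection. So $u$ does not depend on $\sigma$. Setting $\la=0$ in \eqref{mehler}, we get $u=\frac1{\G(s)}\int_0^\infty t^{s-1}e^{t\Delta_z}(u^p)dt$ in $\R^m$. For $2s\ge m$ this integral diverges. For $2s<m$ we have $p<\frac{m+2s}{m-2s}$, contradicting Theorem B(ii).

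So (I) holds. After the normalisation of Lemma \ref{L:hyp}, the function $w=h^\alpha u$ is $O(k+1)$-invariant on $\mathbb S^{m+k}$, hence bounded, and $\mu(0,1)=1$. For $\sigma_0=0$ and $r=1$ we have $D=\{\eta_0>0\}$, and $\Phi$ is the reflection $\eta_0\mapsto-\eta_0$. Put $W=pw^{p-1}$. By \eqref{transfer}, $V^{1/2}LV^{1/2}$ is unitarily equivalent to the restriction of $W^{1/2}\mathcal KW^{1/2}$ to functions odd in $\eta_0$. Therefore
\begin{equation}\label{stable}
\int W^{1/2}\phi\ \mathcal K(W^{1/2}\phi)\le\int\phi^2\qquad\text{for all $\phi\in L^2$ odd in $\eta_0$.}
\end{equation}

\emph{Step 3: rotating planes on the round sphere.} By \eqref{transfer} and \eqref{same},
\[
w=\kappa(w^p)\qquad\text{on }\mathbb S^{m+k}.
\]
For $e\in\mathbb S^{m+k}$ let $D_e=\{\omega\cdot e>0\}$, and let $\omega^e$ be the reflection of $\omega$ in $e^\perp$. The kernel $L_e(\omega,\omega')=\kappa(\omega,\omega')-\kappa(\omega^e,\omega')$ is positive on $D_e\times D_e$, since $\kk$ increases in $\tau$. The functions $w(\omega)$ and $w(\omega^e)$ satisfy \eqref{diff} with $L=L_e$ and $E=0$. By \eqref{tame}, the eigenvalue $\mu(e)$ of $L_e$ at $w$ is continuous in $e$.

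Let $e_0$ be the direction of $\eta_0$, and extend functions on $D_{e_0}$ by odd reflection. Then $L_{e_0}$ acts as $\kappa$, and $W^{1/2}\kappa W^{1/2}$ preserves $\mathcal C$. By \eqref{cone} the eigenfunction $\phi$ lies in $\mathcal C$. From \eqref{less} and \eqref{stable},
\[
\mu(e_0)\int\phi^2=\int W^{1/2}\phi\ \kappa(W^{1/2}\phi)<\int W^{1/2}\phi\ \mathcal K(W^{1/2}\phi)\le\int\phi^2 .
\]
So $\mu(-e_0)=\mu(e_0)<1$. By continuity, $\mu(e)<1$ and $\mu(-e)<1$ for all $e$ in a cap centred at $e_0$. Lemma \ref{L:convex}(a), applied in $D_e$ and in $D_{-e}$, gives $w(\omega^e)=w(\omega)$ for these $e$.

If the reflections in $e^\perp$ and $e_0^\perp$ preserve $w$, so does the reflection in $(2(e\cdot e_0)e-e_0)^\perp$. The radius of the cap can thus be doubled repeatedly, and $w$ is invariant under all reflections. Hence $w$ is constant, and Step 1 completes the proof.
\end{proof}

To obtain the sharp inequality we only need an extremal to exist. The use of hyperbolic rearrangement for $\B$ is due to Beckner \cite{Be}.

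\begin{proof}[Proof of Corollary \ref{C:sharp}]
Since $K>0$, it suffices to consider $f\ge0$, and every extremal has one sign. Regard $F=\rho^\beta f$ as a function on $H^{k+1}\times\mathbb S^{m-1}$. Up to a constant factor, $F$ and $f$ have the same $L^{(p+1)/p}$ norm. If $d$ is the hyperbolic distance between $X$ and $X'$, then $R=2\sqrt{\rho\rho'}\cosh\frac d2$. So $\int f\,\I f$ is a constant multiple of
\[
\iint\kk\big(\cosh\tfrac d2,\,2\theta\cdot\theta'\big)F(X,\theta)F(X',\theta').
\]
For fixed $\theta,\theta'$ this kernel decreases in $d$. The rearrangement inequality in hyperbolic space \cite[Chapter 7]{Ba} states that such a double integral over $H^{k+1}$ does not decrease when both functions are replaced by their symmetric decreasing rearrangements about one point. We may therefore take $f=h^{-\beta}g$ with $g$ invariant under $O(k+1)$.

For such $g$ the quadratic form is that of $\kappa$, by \eqref{same}. By \eqref{young}, Young's inequality and approximation by continuous kernels, $\kappa:L^{(p+1)/p}\to L^{p+1}$ is compact. Hence an extremal exists.

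If $f\ge0$ is any extremal, its Euler--Lagrange equation says that a multiple of $f^{1/p}\in L^{p+1}$ solves \eqref{yam}. Lemma \ref{L:pot}(iii) and Theorem \ref{T:main} then identify $f$. For $f=h^{-\beta}$ the quotient in \eqref{hls} equals $\Lambda\big(\int h^{-Q/2}\big)^{-2s/Q}$, which is $1/\mathcal S$ by \eqref{int}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:H}]
The operator $\mathscr L_s^{-1}$ is given by \eqref{riesz} with $\mathscr L$ in place of $\B$, and it commutes with left translations. In logarithmic coordinates $\mathscr L=\B+\sum_{\ell=1}^k\Theta_\ell\,\partial_{\sigma_\ell}$, where the $\Theta_\ell$ are infinitesimal rotations of $\R^m$. The last sum commutes with $\B$ and annihilates functions radial in $z$. So $\mathscr L_s^{-1}=\I$ on such functions, and Theorem \ref{T:main} applies.
\end{proof}

We end with two remarks. For $s=1$ the kernel $\kappa$ is the Green function of $-\Delta_{\mathbb S^{m+k}}+\frac14m(Q-2)$. The exponent $p$ is subcritical on $\mathbb S^{m+k}$, so in that case Step 3 could be replaced by the rigidity theorem of Gidas and Spruck \cite{GS}. Finally, the term $\sum\Theta_\ell\partial_{\sigma_\ell}$ is not invariant under reflections in $\sigma$. This is why Step 2 does not extend to arbitrary solutions on $\mathbb G$, and why partial symmetry remains a hypothesis in Corollary \ref{C:H}.

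\end{document}
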